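\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\epsilon}
\newcommand{\uv}{\mathrm{uv}}
\newcommand{\Ch}{\mathrm{Ch}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{An upper bound of Kohn--Luttinger type on the critical temperature for dilute two-dimensional Fermi gases}
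\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the critical temperature of the two-dimensional spin-$\frac12$ Fermi gas with a nonnegative radial interaction of finite range, hard discs included. In terms of the chemical potential $\mu$ and the gas parameter $g=1/|\log(\mu a^2)|$, we prove that, for small $\mu$,
\[
 T_c(\mu)\le\mu\exp\bigl(-g^{-3}|\log g|^{-C_0}\bigr)
\]
with an absolute constant $C_0$. The power $g^{-3}$ is the one predicted by Chubukov in 1993 for the Kohn--Luttinger transition. Earlier constructions of the normal phase with a symmetric Fermi curve stop at temperatures of the form $e^{-c/g}$, and require a weak potential. Between the stated temperature and the Fermi temperature we show that all truncated density matrices are integrable and that the pressure is analytic in the chemical potentials.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%
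\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%

This paper concerns the temperature at which a Fermi gas with purely repulsive forces can become superfluid. Kohn and Luttinger~\cite{KL} argued that the polarization of the Fermi sea creates a small attraction in some angular momentum channel. The resulting transition should lie far below that of an attractive gas with the same coupling strength. Our goal is to prove, for the dilute gas in two dimensions, that the normal phase persists essentially down to the predicted temperature. We start from the time localization of the interaction that Nam, Nguyen, Stuhl and Suhov~\cite{NNSS} used for the Bose gas.

\subsection{The setting}

Let $U:\RR^2\to[0,\infty]$ be radial, measurable, compactly supported and not almost everywhere zero. On the torus $\Lambda=(\RR/L\ZZ)^2$ we consider
\begin{equation}
 H_N=\sum_{i=1}^N(-\Delta_i)+\sum_{i<j}U(x_i-x_j)
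 \qquad\text{on }\ \textstyle\bigwedge^N L^2(\Lambda;\mathbb C^2).
\end{equation}
If $U$ is unbounded, the semigroup is defined by the Feynman--Kac formula. With one chemical potential for each spin, the partition function is the Fock space trace
\[
 Z_L(\beta,\mu_\uparrow,\mu_\downarrow)
 =\Tr e^{-\beta(H-\mu_\uparrow N_\uparrow-\mu_\downarrow N_\downarrow)} .
\]
We study the Gibbs state with $\mu_\uparrow=\mu_\downarrow=\mu>0$ in the degenerate regime $T=\beta^{-1}\le\mu$. Its reduced density matrices are
\[
 \gamma^{(n)}(x_1,\dots,x_n;y_1,\dots,y_n)
 =\langle a^*(y_1)\cdots a^*(y_n)a(x_n)\cdots a(x_1)\rangle ,
\]
where each variable includes a spin. We write $\gamma^{(n)}_{\rm T}$ for their truncated (connected) parts. For example,
\[
 \gamma^{(2)}_{\rm T}=\gamma^{(2)}
 -\gamma^{(1)}(x_1;y_1)\gamma^{(1)}(x_2;y_2)
 +\gamma^{(1)}(x_1;y_2)\gamma^{(1)}(x_2;y_1).
\]
In two dimensions, superfluidity shows itself through a pair correlation that decays too slowly to be integrable. We therefore define, with $\sup\emptyset=0$,
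\begin{equation}\label{Tc}
 T_c(\mu)=\sup\Bigl\{T\in(0,\mu]:\
 \limsup_{L\to\infty}L^{-2}\|\gamma^{(2)}_{\rm T}\|_{L^1}=\infty\Bigr\}.
\end{equation}

The scattering length $a>0$ is defined by the property that the regular radial solution of $(-2\Delta+U)f=0$ is proportional to $\log(|x|/a)$ for large $|x|$. The potential is fixed and $\mu\to0$. The small parameter is
\begin{equation}
 g=\frac1{|\log(\mu a^2)|}.
\end{equation}

\subsection{Main results}

In three dimensions the Kohn--Luttinger attraction appears at second order in the coupling. In two dimensions it does not, because the static polarization is constant for momentum transfers up to twice the Fermi momentum~\cite{Stern}. Chubukov~\cite{Ch} found an attraction at third order and predicted
\begin{equation}\label{prediction}
 \log\frac{\mu}{T_c(\mu)}\sim\frac{\mathrm{const}}{g^3}.
\end{equation}
Feldman, Kn\"orrer, Sinclair and Trubowitz~\cite{FKST} also analyzed the third-order term.

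Non-perturbative results have been limited to much higher temperatures. Following a proposal of Salmhofer~\cite{Sal}, Disertori and Rivasseau~\cite{DR} constructed the normal phase for a circular Fermi curve, an ultraviolet cutoff and a weak coupling $\lambda$, under the condition
\begin{equation}\label{BCS}
 |\lambda|\log(\mu/T)\le c .
\end{equation}
Benfatto, Giuliani and Mastropietro~\cite{BGM03,BGM06} extended this to other symmetric Fermi curves and to the Hubbard model. These proofs do not use the sign of $\lambda$. Since an attractive gas is expected to become superfluid at $|\lambda|\log(\mu/T)\sim1$, no proof of this kind should be able to pass \eqref{BCS}. Feldman, Kn\"orrer and Trubowitz~\cite{FKT} reached zero temperature, but for asymmetric Fermi curves, where the Cooper channel is suppressed from the outset. The following theorem uses the repulsion to reach the power in \eqref{prediction}.

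\begin{theorem}[Critical-temperature bound]\label{theo-main}
There is an absolute constant $C_0$ with the following property. For every $U$ as above there is $\mu_0>0$ such that, whenever
\begin{equation}\label{range}
 0<\mu<\mu_0\qquad\text{and}\qquad
 0\le\log(\beta\mu)\le g^{-3}|\log g|^{-C_0},
\end{equation}
there are constants $r>0$ and $B_0,B_1,\ldots<\infty$, independent of $L$, for which the following holds when $L$ is large.
\begin{enumerate}
\item[(i)] For complex $\mu_\uparrow,\mu_\downarrow$ within distance $r$ of $\mu$, the function $Z_L$ has no zeros, and $|\log Z_L|\le B_0L^2$.
\item[(ii)] For every $n\ge1$ we have $\|\gamma^{(n)}_{\rm T}\|_{L^1}\le B_nL^2$.
\end{enumerate}
In particular,
\begin{equation}\label{main-bound}
 T_c(\mu)\le\mu\exp\bigl(-g^{-3}|\log g|^{-C_0}\bigr).
\end{equation}
\end{theorem}

By (i) and Vitali's theorem, the limiting pressure is analytic in both chemical potentials. Thus there is also no spontaneous magnetization and no density jump in the range \eqref{range}.

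Theorem~\ref{theo-main} is only an upper bound, and it does not show that a superfluid phase exists. It falls short of \eqref{prediction} by a power of $|\log g|$, so it does not identify the constant there. The sector counting in the proof is specific to two dimensions.

For strong potentials even the range \eqref{BCS} is not covered by the works cited above. Ginibre's expansion~\cite{Gin} allows hard cores but needs a fugacity below one. The asymptotics of the energy and of the pressure of dilute Fermi gases~\cite{LSS,Sei,HSS} do not control correlations at large distances.

\subsection{The strategy}

The proof has two parts. The first turns the dilute gas into a weakly coupled field theory. In~\cite{NNSS}, which refines \cite[Lemma~V.3]{SU}, the interaction in the Feynman--Kac formula is localized to time intervals of an intermediate length $\tau$ before any heat kernel is estimated. A long interval contains a complete collision, so its cost is governed by scattering and not by the size of $U$. A short interval leaves the free propagation intact. We use this idea with
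\begin{equation}\label{two-scales}
 \tau/a^2\to\infty,\qquad \mu\tau\approx g^4\to0 .
\end{equation}

The positivity argument of~\cite{NNSS} is not available for fermions, so we need an identity. Split an interval into $K$ windows with actions $V_1,\dots,V_K\ge0$, and let $V=\sum V_\kappa$. Then
\begin{equation}\label{intro-gap}
 0\le\frac1K\sum_{\kappa}e^{-(V-V_\kappa)}-e^{-V}\le\frac1K .
\end{equation}
Up to a small remainder, whatever the other particles do, a particle may therefore propagate freely in one randomly chosen window. Cutting the paths in these windows gives a Grassmann integral with a smooth covariance. By the first limit in \eqref{two-scales} its vertices are of order $g$. By the second they are almost pointlike on the Fermi scale.

The second part is a renormalization group analysis over nearly $g^{-3}$ scales. We use the sectors of Feldman, Magnen, Rivasseau and Trubowitz~\cite{FMRT92} and the two sector norms of~\cite{FKT}. The number of scales is only a power of $1/g$, so terms of high order can be estimated crudely. Among the remaining graphs, the $1/N$ counting of~\cite{FMRT93} leaves only chains of bubbles. The flow then follows the picture known from perturbation theory~\cite{FT,Sh}. Particle--hole chains cancel, and the repulsive $s$-wave coupling decreases. The other Cooper couplings start at size $g^3$, up to logarithms, and need about $g^{-3}$ scales to grow.

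Section~\ref{sec-uv} contains the reduction to a field theory. Section~\ref{sec-rg} defines the flow, Section~\ref{sec-flow} controls it, and Section~\ref{sec-final} proves Theorem~\ref{theo-main}.

Throughout, $\ell=\log(1/g)$, and $g$ is as small as needed, depending on $U$. The letters $c,C$ denote absolute constants, and $X\lesssim Y$ means $X\le\ell^CY$.

%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to a weakly coupled field theory}\label{sec-uv}
%%%%%%%%%%%%%%%%%%%%%

Choose $\tau$ so that $\beta/\tau$ is an integer and $\theta=\mu\tau\in[g^4/2,g^4]$. In this section the units of time and length are $\tau$ and $\sqrt\tau$. Thus $\beta\ge g^{-4}$ is an integer, the chemical potential is $\theta$, and the range $R$ of $U$ satisfies $|\log R|\sim1/(2g)$. We take $L\ge\beta$ large, depending on $\beta$.

Grassmann fields are defined on $\XX=\ZZ\times\RR^2$. They are $\beta$-antiperiodic in time, $L$-periodic in space, and carry a spin. A \emph{vertex} with $e$ legs is a translation-invariant homogeneous polynomial of degree $e$ in the fields. Its kernel $V_e$ is a finite measure on $\XX^e$ modulo translations. Summing over discrete indices, we put
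\[
 \|V_e\|=\int(1+\diam)^3|V_e|,\qquad \|V_e\|^\circ=\int|V_e| .
\]
Let $h=-\Delta-\theta$ and $d=1/100$, and let $S$ be the time shift $(Sf)(t)=f(t-1)$. For fields $\phi=(\phi_\kappa)_{1\le\kappa\le98}$ define
\[
 (B_-f)_\kappa=e^{-\kappa dh}f,\qquad
 B_+\phi=\sum_\kappa e^{-(1-\kappa d-d)h}\phi_\kappa,\qquad
 G=\tfrac1{98}e^{-dh},
\]
\begin{equation}\label{Gamma}
 z=S^{-1}-e^{-h},\qquad \Gamma=G+GB_-z^{-1}B_+G .
\end{equation}
The Gaussian Grassmann integral with $\langle\phi\bar\phi\rangle=\Gamma$ is written $\int d\mu_\Gamma$.

Let $\eta,\bar\eta$ be Grassmann sources at the times $\beta\ZZ$. We denote by $\cZ(\zeta,\eta)$ the generating function of the unnormalized density matrices at chemical potentials $\theta+\zeta_\uparrow$ and $\theta+\zeta_\downarrow$. Thus $\cZ(\zeta,0)=Z_L$, and the kernels of $\log\cZ(0,\eta)$ are constant multiples of the $\gamma^{(n)}_{\rm T}$.

\begin{theorem}[Effective interaction]\label{theo-uv}
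For $|\zeta|\le1/10$,
\begin{equation}\label{representation}
 \cZ(\zeta,\eta)=e^{c(\zeta)}\int d\mu_\Gamma(\phi)\,
 \exp\bigl(V+V^{\rm fs}+V^{\rm ext}\bigr),
\end{equation}
where $c(\zeta)$ is analytic, $|c(\zeta)|\le C\beta L^2$, and the following holds.
\begin{enumerate}
\item[(a)] The kernels of $V$ do not depend on $\beta,L,\zeta$. They are real and invariant under space and spin rotations. We have $V_2=0$ and $\|V_e\|\le C^eg^{e/2-1}$. A two-leg Feynman graph on $\XX$ with vertices from $V$ vanishes if each line is $G$, or $GB_-DB_+G$ with $D$ supported at positive times.
\item[(b)] $V^{\rm fs}$ does not depend on $\zeta,\eta$, and $\|V^{\rm fs}_e\|^\circ\le C^eg^{e/2-1}\beta^{-3}$.
\item[(c)] $V^{\rm ext}$ is analytic in $\zeta$, vanishes for $\zeta=\eta=0$, and satisfies $\|V^{\rm ext}_e\|^\circ\le C^eg^{e/2-1}$, where $e$ includes the source legs.
\item[(d)] Substitute $\phi=GB_-\psi$ and $\bar\phi=\bar\psi B_+G$. At zero momenta, $V_4$ agrees with $-v\int\bar\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow\psi_\uparrow$, where $v\ge c_Ug$ for a constant $c_U>0$.
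\end{enumerate}
\end{theorem}

\subsection{Feynman--Kac representation and worms}

By~\cite{Gin}, $\cZ$ is the partition function of a gas of Brownian loops and open paths in $\Lambda$. A loop of duration $n\beta$ has weight $(-1)^{n-1}n^{-1}dx\,dW^{n\beta}_{xx}$, where $dW$ is the unnormalized bridge measure. An open path carries $\bar\eta(\text{end})\eta(\text{start})$. Every path has a spin and a factor $e^{\theta+\zeta}$ per unit time. The interaction is $e^{-\cV}$, where $\cV$ sums $\int U$ over all pairs of distinct path pieces that are simultaneous modulo $\beta$. The power series in $e^{\zeta}$ is entire, by comparison with the ideal Fermi gas. To keep the kernels translation invariant we allow sources at all integer times, and restrict them to $\beta\ZZ$ at the end.

A \emph{slice} is the part of a path between consecutive integer times. Divide it into $100$ \emph{windows} of length $d$, numbered $0,\dots,99$. Give each slice a label $\kappa\in\{*,1,\dots,98\}$. A numerical label switches off all interactions of this slice in window $\kappa$, while $*$ changes nothing. Let $\mathsf u$ be the uniform distribution on $\{1,\dots,98\}$. For every slice we insert
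\begin{equation}\label{split}
 \delta_*=\mathsf u+\sD,\qquad \sD=\delta_*-\mathsf u .
\end{equation}

A slice carrying $\mathsf u$ has a free window. Integrating over the path in that window gives the kernel $G$, and we cut the path there. The remaining pieces are called \emph{worms}. An open worm runs between two cuts or sources, and a closed worm is an uncut loop. A worm $w$ contains $b(w)\ge0$ complete slices, all of which carry $\sD$.

Attach $\phi_\kappa$ to the start of a worm and $\bar\phi_\kappa$ to its end when these are cuts in window $\kappa$. Assign the factors $e^\zeta$ to the integer times, which always lie in worms. This defines a measure $\mathfrak m$ on worms, and
\begin{equation}\label{worm-gas}
 \cZ(\zeta,\eta)=\int d\mu_G\sum_{n\ge0}\frac1{n!}
 \int\prod_{a=1}^nd\mathfrak m(w_a)\ \sD^\otimes e^{-\cV}
\end{equation}
as power series in $e^\zeta$. Here $\sD^\otimes$ sums over the labels of all complete slices. Indeed, Wick's rule reconnects the worms in all possible ways. Each closed cycle gives a factor $-1$, and antiperiodicity gives $(-1)^n$ for duration $n\beta$.

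\subsection{Time localization and the two-body estimates}

The next lemma is the many-particle form of \eqref{intro-gap}.

\begin{lemma}[Time localization]\label{lem-gap}
Fix finitely many worms with $b$ complete slices in total. Let $\cV'$ be the sum of any subset of the pair interactions in single windows. Then $|\sD^\otimes e^{-\cV'}|\le(3/98)^b$.
\end{lemma}

\begin{proof}
For each pair interaction $V\ge0$ in a window $k$, introduce an independent Bernoulli variable with mean $1-e^{-V}$. If it equals one, require that one of the two pieces be switched off in window $k$. Then $e^{-\cV'}$ is the probability that all requirements are met. It thus suffices to bound $\sD^\otimes$ applied to the indicator of a system of conditions. Each condition reads ``$\kappa_a=k$ or $\kappa_{a'}=k$'', or ``$\kappa_a=k$'', or is false.

Let $m_b$ be the supremum of the absolute value over all such systems, so that $m_0=1$. Let $b\ge1$. If there is no condition the value is zero, because $\sD$ has total mass zero. Otherwise expand one condition, using
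\[
 1_{\{\kappa_a=k\text{ or }\kappa_{a'}=k\}}
 =1_{\{\kappa_a=k\}}+1_{\{\kappa_{a'}=k\}}-1_{\{\kappa_a=\kappa_{a'}=k\}}.
\]
Fixing a label gives a factor $-1/98$ and leaves a system of the same type. Hence $m_b\le\frac2{98}m_{b-1}+\frac1{98^2}m_{b-2}$, with $m_{-1}=0$. The claim follows by induction.
\end{proof}

Let $X$ be planar Brownian motion with generator $2\Delta$. For a window $I$, let $\cS_I$ be the set of points within distance $R$ of $X(I)$.

\begin{lemma}[Two-body estimates]\label{lem-sausage}
For $k\ge1$ and $I\ne I'$,
\[
 \EE|\cS_I|^k\le k!(Cg)^k,\qquad \EE|\cS_I\cap\cS_{I'}|\le Cg^2,
\]
\[
 v_*:=\int_{\RR^2}\EE\bigl[1-e^{-\int_IU(x+X_t)dt}\bigr]dx\ge c_Ug .
\]
\end{lemma}

\begin{proof}
Let $q(x)$ be the probability of reaching the disc of radius $R$ from $x$ within time $d$. Let $o(x)$ be the expected time spent in the disc up to time $2d$. From any point of the disc, the expected occupation up to a time of order one is comparable to $R^2|\log R|$. The strong Markov property gives $q\le CgR^{-2}o$. Since $\|o\|_1+\|o\|_2\le CR^2$, we get $\|q\|_1+\|q\|_2\le Cg$. The reverse comparison gives $\|q\|_1\ge cg$.

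Order $k$ points by their hitting times and use the strong Markov property again. This bounds $\EE|\cS_I|^k$ by $k!$ times the $k$th power of the mean area for radius $2R$. For $I$ before $I'$, condition on the position at the end of $I$. Past and future are independent, so $\EE|\cS_I\cap\cS_{I'}|\le\|q\|_2^2$. Finally, a path that reaches the disc is killed by $U$ within a further time $R^2$ with a probability bounded below in terms of $U$ only. Together with $\|q\|_1\ge cg$ for time $d/2$, this bounds $v_*$ from below.
\end{proof}

\subsection{Proof of Theorem~\ref{theo-uv}}

The sum in \eqref{worm-gas} is the exponential of $\sum_{n\ge1}\frac1{n!}\int\prod d\mathfrak m\,\sD^\otimes\varphi$, where $\varphi$ is the Ursell function. Penrose's identity~\cite{Pen} states that
\[
 \varphi=e^{-\sum_a\cV_a}\sum_{T}\prod_{ab\in T}(e^{-\cV_{ab}}-1)
 \prod_{ab\in T^*}e^{-\cV_{ab}} .
\]
Here $\cV_a$ and $\cV_{ab}$ are the self- and pair interactions, $T$ runs over trees on $\{1,\dots,n\}$, and $T^*$ is a set of pairs outside $T$ determined by $T$. Write $w\sim w'$ if the two worms come within distance $R$ at equal times modulo $\beta$. Expanding the product over $T$ and applying Lemma~\ref{lem-gap} gives
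\begin{equation}\label{ursell}
 |\sD^\otimes\varphi|\le2^{n-1}\prod_a(3/98)^{b(w_a)}
 \sum_T\prod_{ab\in T}1_{\{w_a\sim w_b\}} .
\end{equation}
Including the fugacity, a worm thus has weight at most $C\,20^{-b(w)}$ relative to Wiener measure.

For two paths $\omega,\omega'$ over one window, let $A(\omega,\omega')$ be the area of the set of translations that bring them within distance $R$ at some time. Define the size of a worm by
\[
 \mathsf s(w)=\sum_{\text{windows }\omega\text{ of }w}
 \Bigl(1+\diam\omega+g^{-1}\bigl(\EE_{\omega'}A(\omega,\omega')^2\bigr)^{1/2}\Bigr).
\]
For an open worm the summands are independent, and they have uniform exponential moments by Lemma~\ref{lem-sausage}. Hence $\int e^{c\mathsf s}dW\le C2^{b}$ for a small $c$. The same holds for closed worms. To see this, use $e^{x+y}\le e^{2x}+e^{2y}$ for the two halves of the loop and bound the heat kernel of the unused half by a constant. For the same reason, the marginal of one window of a closed worm is at most a constant times Wiener measure. Cauchy--Schwarz now yields
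\[
 \int20^{-b(w')}1_{\{w\sim w'\}}\,\mathsf s(w')^k\,dW(w')\le g\,\mathsf s(w)\,C^{k+1}k!,
\]
where the integral includes the type and the position of $w'$.

Integrate each tree in \eqref{ursell} from its leaves. For the degrees $d_a$, Cayley's formula gives $\sum_T\prod_a(d_a+3)!\le C^nn!$. Thus clusters of $n$ worms contribute at most $C^ng^{n-1}$ per unit volume, even with the extra weight $(\sum_a\mathsf s(w_a))^3$. This weight controls $(1+\diam)^3$. A cluster with $e$ legs has $n\ge e/2$.

A single open worm without self-interaction contributes only if $b(w)=0$. For $\zeta=\eta=0$ these worms give the quadratic form $\bar\phi B_-SB_+\phi$. Since $B_+GB_-=e^{-h}$, absorbing this form changes $G$ into $\Gamma$. It also produces the ideal-gas partition function $\det(1-Se^{-h})$. This computation is first done with finitely many Fourier modes. It extends by Gram's inequality, because the symbols of $G$ and $\Gamma$ have normalized sums bounded by $C$. The same inequality shows that the right side of \eqref{representation} is analytic for $|e^\zeta|<e^{1/5}$. So the identity of power series is an identity of functions. The clusters without legs and the determinant make up $c(\zeta)$.

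Let $V$ be the sum over clusters with $n\ge2$ and $\zeta=\eta=0$, computed in $\RR\times\RR^2$ without closed worms. Clusters with $\sum\mathsf s(w_a)<\beta/4$ are the same there as on the torus, since they contain neither closed nor self-interacting worms. The weight bounds the other clusters, which proves (b). The dependence on $\zeta$ and $\eta$ is collected in $V^{\rm ext}$, which gives (c).

The bounds and symmetries in (a) are now clear. In a graph as in (a), each line joins the end of a worm to the start of a later one. With two external legs, all worms would form a single sequence and be disjoint in time. But every cluster in $V$ contains two simultaneous worms. This proves (a).

The number $v$ in (d) is the integral of $\sD^\otimes(1-e^{-\cV_{12}})$ over two worms of opposite spin, with a factor $\frac1{98}e^{O(\theta)}$ at each end. Let $Y_I$ be the Bernoulli variable of their interaction in the window $I$. Let $1_I$ indicate that neither worm is switched off there. The quantity
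\[
 1-\prod_I(1-Y_I1_I)-\sum_IY_I1_I
\]
vanishes unless two of the $Y_I$ equal one. It is a combination of $O(1+b)$ indicators of the type treated in Lemma~\ref{lem-gap}. By Lemma~\ref{lem-sausage} it contributes $O(g^2)$.

In the term $Y_I1_I$, a worm survives $\sD^\otimes$ only if it has no complete slice other than possibly the one containing $I$. In that slice it starts before $I$, ends after $I$, or is complete. The three weights are $\mathsf u(\kappa<I)$, $\mathsf u(\kappa>I)$ and $\mathsf u(\kappa=I)$, and their sum is one. Hence $v=100\,v_*(1+O(\theta))+O(g^2)$, which proves (d). \qed

%%%%%%%%%%%%%%%%%%%%%
\section{The renormalization group}\label{sec-rg}
%%%%%%%%%%%%%%%%%%%%%

In this section and the next we take $\beta=L=\infty$ and start from $V$. Effective interactions are then sequences of kernels on $\XX$, defined by the expansion below. We return to the torus in Section~\ref{sec-final}.

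Momenta are written $p=(\omega,k)$, and $dp$ includes $(2\pi)^{-3}$. Fix a smooth nonincreasing function $\chi$ that equals one on $[0,\frac18]$ and zero on $[\frac14,\infty)$. The scale ratio $M$ is a large absolute power of $4$.

\subsection{One integration}

Suppose we are given a norm $\mathsf d$ on space-time and finitely many closed sets of momenta, called \emph{sectors}. We identify a vertex $W_e$ with its antisymmetrized Fourier transform, a function of $e$ momenta subject to momentum conservation. For a tuple of sectors $\bs=(s_1,\dots,s_e)$, put
\begin{equation}\label{restriction}
 |W_e|_\bs=\inf\Bigl\{\int(1+\diam_{\mathsf d})^3|K|:\
 \widehat K=W_e\text{ on }s_1\times\dots\times s_e\Bigr\}.
\end{equation}
This norm dominates the supremum, and it decreases when the sectors or $\mathsf d$ are made smaller. It vanishes unless $\bs$ is \emph{admissible}, that is, compatible with momentum conservation.

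For $k=1,3$, let $\|W_e\|_k$ be the maximum, over $k$ legs and their sectors, of the sum of $|W_e|_\bs$ over the other sectors. We set $\|W_2\|_3=0$. Let $C=\sum_sC_s$ be a covariance such that $\widehat C_s$ is supported in $s$ and
\[
 \int(1+\mathsf d)^3|C_s|\le\alpha,\qquad \int|\widehat C_s|\,dp\le\gamma^2 .
\]
With a parameter $\fl>0$, define
\[
 N_1(W)=\sum_e8^e\alpha\gamma^{e-2}\|W_e\|_1,\qquad
 N_3(W)=\fl^{-1}\sum_e8^e\alpha\gamma^{e-2}\|W_e\|_3 .
\]
Define $N_1'$ and $N_3'$ in the same way without the factor $8^e$. Let $\cR W=\sum_n\cR_n(W,\dots,W)$ be the cumulant series of $\log\int d\mu_C(\psi')\,e^{W(\psi+\psi')}$, without its constant term.

\begin{lemma}[One step]\label{lem-step}
For $W'=\cR_n(W^1,\dots,W^n)$,
\[
 N_1'(W')\le\prod_aN_1(W^a),\qquad
 N_3'(W')\le\sum_aN_3(W^a)\prod_{b\ne a}N_1(W^b).
\]
Each single Feynman graph obeys the same bounds. If two of the three fixed legs belong to one vertex, that vertex is the one measured by $N_3$.
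\end{lemma}

\begin{proof}
We use the fermionic tree formula~\cite{AR,SW}. It writes $n!\,\cR_n$ as a sum over the ways of joining the vertices into a tree by lines $C_s$, and of declaring each remaining leg external or internal. The internal legs give a determinant with entries $t_{ab}\delta_{ss'}C_s(x-y)$. This determinant is averaged over positive semidefinite matrices $(t_{ab})$ with unit diagonal, indexed by the vertices.

Gram's inequality bounds the determinant by $\gamma$ per internal leg. For a single graph use $|C_s|\le\gamma^2$ instead. Once all sectors are fixed, each vertex may be represented by any kernel allowed in \eqref{restriction}. Integration over positions gives $\alpha$ per tree line, since the weight is submultiplicative along the tree.

If one external sector is fixed, root the tree at that leg and sum the sectors from the leaves. If three are fixed, the paths between them meet at one vertex. Orient these paths from the fixed legs towards that vertex, and all side branches away from the paths. Then that vertex has three fixed sectors and every other vertex has one.

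Finally, Cayley's formula bounds the number of trees, with the choice of their legs, by $n!\prod_a4^{e_a}$. The choice of the external legs gives at most $\prod_a2^{e_a}$.
\end{proof}

In particular, $N'(W')\le\prod_aN(W^a)$ for each of the norms $N=N_1+tN_3$ with $t\ge0$.

\subsection{From the scale $\tau$ to the Fermi scale}\label{sec-first}

Here we use a single sector. First integrate out the covariance $G+GB_-(1-\chi(k^2))z^{-1}B_+G$. For it we have $\alpha\le C$, and any $\gamma\ge C$ is allowed. The remaining field is $GB_-\psi$, where $\psi$ has covariance $\chi(k^2)/z$. Let $W^\uv(\psi)$ be the resulting interaction. Theorem~\ref{theo-uv}(a) and Lemma~\ref{lem-step}, used with $\gamma^2=c/g$ and with $\gamma=C$, give
\begin{equation}\label{Wuv}
 W_2^\uv=0,\qquad \|W^\uv_e\|\le(Cg)^{e/2-1},\qquad \|W_4^\uv-V_4\|\le Cg^2 .
\end{equation}

From now on we use units with $\mu=1$. The time lattice is $\theta\ZZ$, and
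\[
 z(p)=\theta^{-1}\bigl(e^{i\theta\omega}-e^{-\theta(k^2-1)}\bigr).
\]
The norms $N$ and the values of four-leg vertices are dimensionless, so they are unchanged.

For $\eps=\theta^{-1},\theta^{-1}/M,\dots$, as long as $\eps\ge16M$, integrate out $[\chi(k^2/\eps)-\chi(Mk^2/\eps)]/z$. For the first $\eps<16M$, integrate out $[\chi(k^2/\eps)-\chi(M|z|)]/z$. With $\mathsf d=\eps|t|+\eps^{1/2}|x|$, a dyadic decomposition in $\omega$ shows that we may take $\alpha=C_M/\eps$ and $\gamma^2=C_M\ell\eps$.

Before the last step the covariances are supported in $k^2\ge2$, and hence at positive times. By Theorem~\ref{theo-uv}(a) they generate no two-leg vertex. For $e\ge6$, passing from $N'$ at one scale to $N$ at the next gives a factor $8^eM^{-(e-4)/2}\le\frac18$. There are $O(\ell)$ steps. By induction, the part with $e\ge6$ and the change of the four-leg vertex in each step are $\lesssim g^2$.

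Write the result as $W_0=Q_0+F_0+H_0$, where the terms have two, four and at least six legs. Then
\begin{equation}\label{initial}
 N(W_0)\lesssim g,\qquad N(H_0)+N(F_0-W_4^\uv)\lesssim g^2 .
\end{equation}
Because of the factor $\ell$ in $\gamma^2$, this also holds for the norms of scale $j=0$ defined next.

\subsection{Sectors and the definition of the flow}

Put $\eps_j=M^{-j-1}$ and $\fl_j=2\pi\eps_j^{1/2}$. Near the Fermi circle we use $z$ and the polar angle $\vartheta$ of $k$ as coordinates. At scale $j$ we have an inverse propagator
\[
 A_j=a_j(\operatorname{Re}z-\nu_j)+ib_j\operatorname{Im}z,
 \qquad a_j,b_j\in[\tfrac9{10},\tfrac{11}{10}],\quad\nu_j\in\RR .
\]
We also have a covariance $D_j$ supported in the shell $S_j=\{|z-\nu_j|\le\eps_j\}$, and an interaction $W_j=Q_j+F_j+H_j$. Initially $A_0=z$ and $D_0=\chi(M|z|)/z$. Set
\[
 \chi_j=\chi(|A_j|/\eps_{j+1}),\qquad C_j=D_j-\chi_j/A_j .
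\]

Let $Q_j'$ be the two-leg part of $\cR W_j$ for the covariance $C_j$. By symmetry it is a scalar function of $z$, and $Q_j'(\bar z)=\overline{Q_j'(z)}$. Let $\cL_j$ be its first-order Taylor polynomial in $(\operatorname{Re}z,\operatorname{Im}z)$ at $\nu_j$. Moving $\cL_j$ into the Gaussian measure gives
\begin{equation}\label{flow}
 W_{j+1}=\cR W_j-\cL_j,\qquad A_{j+1}=A_j-\cL_j,\qquad
 D_{j+1}=\frac{\chi_j}{A_j-\chi_j\cL_j}.
\end{equation}

Divide the circle into arcs of length $\fl_j$. A sector of scale $j$ is the part of $S_j$ over two adjacent arcs. We use $\mathsf d=\eps_j(|t|+|x|)$, $\fl=\fl_j$, and a smooth angular partition of unity $(\xi_s)$ subordinate to the sectors. Suppose that $\Phi(z)$ is supported in $|z-\nu_j|\le2\eps_j$ and that $|\partial^n\Phi|\le B\eps_j^{-n}$ for $n\le20$. Since $\fl_j^2\le C\eps_j$, integration by parts bounds the kernel of $\Phi\xi_s$ by
\begin{equation}\label{decay}
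 CB\eps_j^2\fl_j\bigl(1+\eps_j|t|+\eps_j|x_\parallel|+\fl_j|x_\perp|\bigr)^{-20},
\end{equation}
where $x_\parallel$ is the component in the direction of $s$. We may therefore take $\alpha=C_M/\eps_j$ and $\gamma^2=C_M\eps_j\fl_j$ for $C_j$.

Put $\sigma_j=N_1'(Q_j')$, which will always tend to zero with $g$. In one step, $a_j$ and $b_j$ change by $O(\sigma_j)$ and $\nu_j$ changes by $O(\sigma_j\eps_j)$. In particular each sector lies in a sector of the preceding scale. Moreover, on a set where $|A_j|\asymp\eps_j$ and outside which both sides vanish,
\begin{equation}\label{symmetric}
 C_j=\frac{\chi(|A_j|/\eps_j)-\chi(|A_j|/\eps_{j+1})}{A_j}+O(\sigma_{j-1}/\eps_j).
\end{equation}

For a leg with momentum $(\omega,k)$, let $u=\pm k/|k|$, with opposite signs for $\psi$ and $\bar\psi$. The next lemma goes back to~\cite{FMRT92}; see also~\cite{BGM03}. The constants in the two following lemmas do not depend on $M$.

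\begin{lemma}[Sector counting]\label{lem-count}
(a) In an admissible four-tuple of scale $j$, the legs split into two pairs with $|u_a+u_b|\le C\fl_j$ in each pair. If the lines of the two pairs form an angle $\varphi\ge C\fl_j$, the total signed momentum of each pair is at most $C\eps_j/\varphi$.

(b) Let $i\le j$, $e\ge4$ and $k\in\{1,3\}$. Then
\[
 N_k(W_e)\text{ at scale }j\ \le\
 C^eM^{-(j-i)(e-4)/4}\,N_k'(W_e)\text{ at scale }i .
\]
\end{lemma}

\begin{proof}
Admissibility gives $|\sum_au_a|\le Ce\,\eps_j$. For unit vectors in the plane,
\[
 |u_1+u_2|\,|u_1+u_3|\,|u_2+u_3|=\bigl||u_1+u_2+u_3|^2-1\bigr| .
\]
For $e=4$ the right side is $O(\eps_j)$, and the largest factor on the left is at least $\frac23$. This proves (a).

For (b), we count the admissible tuples of scale $j$ inside a given tuple of scale $i$. With three sectors fixed there are at most $C^e(\fl_i/\fl_j)^{e-4}$, because the last sector is determined up to $Ce$ choices. With $s_1$ fixed we claim that there are at most $C^e(\fl_i/\fl_j)^{e-3}$. Since $\alpha\gamma^{e-2}$ scales as $\eps_j^{-1+3(e-2)/4}$, these two counts imply (b).

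Let $\varphi\ge\fl_j$ be the largest angle between the lines $\RR u_a$, $a\ge2$, rounded up dyadically. Let it be attained by the pair $a,b$. The line $\RR u_1$ is within $Ce\varphi$ of these lines. The other $e-3$ sectors can thus be chosen in at most $Ce(C\min\{\varphi,\fl_i\}/\fl_j)^{e-3}$ ways.

After that, $u_a$ and $u_b$ lie in boundedly many arcs of length $\varphi/100$. Suppose that $\varphi\ge100\fl_j$, and compare two solutions $u,u'$ in the same arcs. Projecting the difference of the two conservation laws on $u_b+u_b'$ gives $\varphi|u_a-u_a'|\le Ce^2\fl_j\varphi$. The same holds for $b$. So there are at most $Ce^4$ choices for these two sectors. The sum over $\varphi\le C\fl_i$ is geometric, and only boundedly many larger values of $\varphi$ occur.
\end{proof}

\begin{lemma}[Localization]\label{lem-local}
Let $i<j$.

(a) Let a kernel with at most four legs have weighted norm one at scale $i$. Suppose one of its independent momenta is confined to a ball of radius $r\ge\eps_j$. Replacing that momentum by the centre of the ball changes the vertex by at most $Cr/\eps_i$ in the norm \eqref{restriction} of scale $j$.

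(b) Let $Q$ be a function of $z$ with norm at most one on every sector of scale $i$. Let $n\in\{1,2\}$, and let $\cL$ be its Taylor polynomial of degree $n-1$ at a point of $S_j$. Then $Q-\cL$ has norm at most $CM^{-n(j-i)}$ on every sector of scale $j$.
\end{lemma}

\begin{proof}
We use the elementary inequality
\begin{equation}\label{weights}
 \min\{1,r|x|\}^n(1+\eps_j|x|)^3\le C(r/\eps_i)^n(1+\eps_i|x|)^3,\qquad n=1,2 .
\end{equation}
For (a), let $q$ be the deviation from the centre. The function $(e^{iqy}-1)\chi(|q|/8r)$ of $q$ has a kernel of weighted norm at most $C\min\{1,r|y|\}(1+\eps_j|y|)^3$. Now apply \eqref{weights}.

For (b), take a kernel $K$ representing $Q$ on a sector of scale $i$ that contains a $C\eps_j$-neighbourhood of the given sector. Let $\tilde Q$ be the convolution of $Q$ with an even, rotation-invariant mollifier of width $\eps_j$. Near the given sector, $\tilde Q$ is represented by $K(x)\varphi(\eps_jx)$, with $\varphi$ a Schwartz function and $\varphi=1+O(|x|^2)$.

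By \eqref{weights}, the difference $Q-\tilde Q$ and its Taylor polynomial have the required bound. The function $\tilde Q$ depends only on $z$, and its derivatives of order $n'\ge n$ are $O(\eps_i^{-n}\eps_j^{n-n'})$. Apply \eqref{decay} to its Taylor remainder, multiplied by a cutoff.
\end{proof}

We now fix $M$ so large that these lemmas give
\begin{equation}\label{contraction}
 N(Q_{j+1})\le\tfrac18\sigma_j,\qquad
 N(H_{j+1})\le\tfrac18N'\bigl((\cR W_j)_{\ge6}\bigr).
\end{equation}
Write $F^{(j)}=F_{j+1}-F_j$. Suppose that $N(F_i)\le y$ for all $i\le j$, where $\ell^Cg\le y\le\ell^{-1}$. Then \eqref{initial}, \eqref{contraction} and Lemma~\ref{lem-step} give by induction
\begin{equation}\label{apriori}
 N(W_j)+\sigma_j\le Cy,\qquad N(H_j)+N'(F^{(j)})\le Cy^2 .
\end{equation}
By Lemma~\ref{lem-count}(a), a four-leg vertex satisfies $N_1(F)\le CN_3(F)\asymp\max_\bs|F|_\bs$. This maximum does not increase from one scale to the next. Put $j_1=\lceil2\ell^3\rceil$. Using $N=N_1+N_3$ and summing the increments, we find
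\begin{equation}\label{early}
 \max_\bs|F_j-W_4^\uv|_\bs\lesssim g^2,\qquad
 \sigma_j+|a_j-1|+|b_j-1|\lesssim g\qquad(j\le3j_1).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on the four-leg vertex}\label{sec-flow}
%%%%%%%%%%%%%%%%%%%%%

Summing \eqref{apriori} controls at most $O(1/g)$ scales. This section goes further. Put
\[
 J=2g^{-3}\ell^{-C_0},\qquad \lambda=g^{9/10},\qquad
 \delta=g^{100},\qquad m=\lceil\ell^2\rceil .
\]
A four-tuple of sectors is \emph{collinear} if all four lie within angle $\delta$ of one line through the origin.

\begin{theorem}[Boundedness of the flow]\label{theo-flow}
If $C_0$ is large enough, the flow \eqref{flow} is defined for all $j\le J$, and
\begin{equation}\label{hyp}
 |F_j|_\bs\le g^{-2}\ \text{ for all }\bs,\qquad
 |F_j|_\bs\le\lambda\ \text{ for all non-collinear }\bs .
\end{equation}
Moreover, $N_1(W_j)\le C\lambda$ and $|a_j-1|+|b_j-1|\lesssim g$.
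\end{theorem}

For $j\le3j_1$ this follows from \eqref{early}. We argue by induction. All statements below are made under the assumption that \eqref{hyp} holds at the scales involved. Their constants do not depend on $C_0$.

Collinear tuples form a fraction $O(\delta+\fl_j)$ of the admissible ones. Hence \eqref{apriori} holds with $y=C\lambda$ for the norm $N=N_1+g^3N_3$, which we use from now on. Note that $2^{-m}$ is smaller than every power of $g$. So is $M^{Cm}\fl_j$ when $j\ge\ell^3$.

\subsection{Reduction to chains}

A \emph{channel} $c$ is a splitting of the four legs into two pairs. The \emph{Cooper channel} pairs the two legs $\psi$, and the other two are \emph{particle--hole channels}. A \emph{chain} in channel $c$ is a sequence of at least two four-leg vertices in which consecutive vertices are joined by two lines. Each end carries one pair of $c$.

A \emph{tadpole} is a line with both ends on one vertex. For $i\le i'$, let $T_{i,i'}$ be the two-leg vertex obtained by closing two legs of $F_i$ with $C_{i'}$. Let $t_j$ be the maximum of $N_1(Q_i)$ and $N_1(T_{i,i'})$, taken at scale $i$, over $j-m\le i\le i'\le j$.

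\begin{proposition}[Graph estimate]\label{prop-graphs}
For $j\ge\ell^3$ we have $F^{(j)}=\sum_c\Ch_j^c+E_j$, where $\Ch^c_j$ is a sum of $\lesssim1$ chains in channel $c$. These chains have at most $50$ vertices, and their vertices $F_i$ and lines $C_i$ have scales in $[j-m,j]$. Moreover,
\begin{equation}\label{graph-error}
 N'(E_j)+N'(Q_j'-Q_j-T_{j,j})\lesssim\lambda t_j+g^{40}.
\end{equation}
We have $|\Ch_j^c|_\bs\lesssim\lambda^2$ for all $\bs$. If the legs in a pair of $c$ satisfy $|u_a+u_b|\ge\delta/10$, then $|\Ch^c_j|_\bs\le g^{40}$.
\end{proposition}

\begin{proof}
Regard $Q_i$ and $F_i$, $j-m\le i\le j$, as given inputs of the recursion $H_{i+1}=(\cR W_i)_{\ge6}$. By \eqref{contraction} this recursion contracts differences in $H$ by a factor $\frac14$. So setting $H_{j-m}=0$ changes $F^{(j)}$ and $Q_j'$ by $O(2^{-m})$.

Now multiply all inputs by a complex number of modulus at most $c/\lambda$. The outputs stay analytic and bounded. By Cauchy's estimate, the terms with more than $50$ vertices contribute $O(\lambda^{51})$.

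There remain $\lesssim1$ Feynman graphs with scale labels. Each is built in boundedly many steps, and every intermediate piece has at least six legs. Use Lemma~\ref{lem-step} for each step and Lemma~\ref{lem-count}(b) between steps. This bounds the graph by a constant times the product of the norms of its vertices.

If the graph has a tadpole, regard that line and its vertex as a single vertex $T_{i,i'}$. The intermediate pieces still have at least four legs, so the same bound applies. Hence a graph with at least two vertices is $O(\lambda t_j)$ if it contains a tadpole or a vertex $Q_i$.

Consider next a graph with $n$ four-leg vertices, no other vertices and no tadpoles. Decompose all its lines with the angular partition of scale $j$, and fix the external sectors. Let $b$ be the number of lines outside a spanning tree. Thus $b=n-1$ for four external legs, and $b=n$ for two. Bound the tree lines in $L^1$ and the others in $L^\infty$. Each choice of sectors then contributes at most
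\[
 M^{Cm}\eps_j^{-(n-1)}(\eps_j\fl_j)^b .
\]

By Lemma~\ref{lem-count}(a), the legs at each vertex are paired up to an angle $CM^m\fl_j$. Fix these pairings. Following the lines through them splits the graph into strands. Of these, $n+1-b$ are open; let $n_0$ be the number of closed ones. There are at most $M^{Cm}\fl_j^{-n_0}$ choices of sectors.

Form the auxiliary graph whose nodes are the strands and whose edges are the $n$ vertices. It is connected, so $n_0\le b$, with equality only if it is a tree. If $n_0<b$ we gain a factor $M^{Cm}\fl_j$, and the contribution is smaller than every power of $g$. In a tree, a closed strand cannot be a leaf, since it would be a tadpole. So the tree is a path between two open strands. The graph is then a chain, and its external legs are paired according to its channel. This proves \eqref{graph-error} and the last assertion.

It remains to bound chains for all $\bs$. With the partition of unity, split one end vertex into a non-collinear part $F'$ and a collinear part $F''$. Then $N_3(F')\le C\lambda$ and $N_1(F'')\le C\delta g^{-2}$. For $F'$, fix the two external legs at this end and one at the other end. Lemma~\ref{lem-step} gives $C\lambda^2$. For $F''$, fix the two legs at the other end and one at this end. This gives $C\delta g^{-4}$.
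\end{proof}

\subsection{Cancellation of tadpoles and particle--hole chains}

Let $f_j^c(p,p')$ be the restriction of $F_j$ to zero total momentum in both pairs of the channel $c$. Here $p$ and $p'$ are the momenta of one leg from each pair, and $f_j^c$ is a matrix in the spins. We write $|f|_{s,s'}$ for the norm \eqref{restriction} in both variables, and $|f(\cdot,p')|_s$ for the norm in the first. A pair $s,s'$ is \emph{transverse} if its lines form an angle at least $\delta/2$. At scale $j$, define
\begin{align*}
 \langle f\rangle&=\max_s\Bigl(\int\sup_z|f(\cdot\,;z,\vartheta)|_s^2\,d\vartheta\Bigr)^{1/2},\\
 [f]&=\max_s\int\sup_{z,z'}|f(\cdot\,;z,\vartheta)-f(\cdot\,;z',\vartheta)|_s\,d\vartheta ,
\end{align*}
where $z,z'$ range over the shell. In both definitions we add the same expression with the arguments of $f$ exchanged. Both quantities decrease as the scale index grows. By \eqref{hyp}, $\langle f_j^c\rangle\le C\lambda$. Put $\rho_j=\max_c[f_j^c]$.

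At zero total momentum, a chain in channel $c$ is a constant times
\begin{equation}\label{chain}
 h(p,p')=\int f_1(p,p_1)f_2(p_1,p_2)\cdots f_n(p_{n-1},p')
 \prod_{a=1}^{n-1}\pi_a(dz_a)\,d\vartheta_a .
\end{equation}
Each $f_a$ is one of the $f_i^c$. The measure $\pi_a(dz)d\vartheta$ is $C_i(p)C_{i'}(-p)dp$ in the Cooper channel, and $C_i(p)C_{i'}(p)dp$ otherwise. It vanishes unless $|i-i'|\le1$, and it has bounded total variation. Cauchy--Schwarz gives, for all $s,s'$,
\begin{equation}\label{chain-bounds}
 |h|_{s,s'}\le C\prod_a\langle f_a\rangle,\qquad
 [h]\le C\lambda\max_a[f_a].
\end{equation}

\begin{lemma}\label{lem-cancel}
For $j\ge j_1-2m$ we have $\sigma_j,\rho_j,t_j\le g^{38}$. For $j\ge j_1$,
\begin{equation}\label{channel-flow}
 f^c_{j+1}=f_j^c+h_j^c+e_j^c ,
\end{equation}
where $h_j^c$ is the restriction of $\Ch_j^c$. The error satisfies $\langle e_j^c\rangle\le g^{30}$, and $|e_j^c|_{s,s'}\le g^{30}$ on transverse pairs. In a particle--hole channel, $|h_j^c|_{s,s'}\lesssim g^{18}$.
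\end{lemma}

\begin{proof}
On the shell $S_i$, the measure $dp$ is a constant times $(1+O(\eps_i))\,d^2A_i\,d\vartheta$. A function of $|A_i|$ multiplied by $A_i^{-1}$ or by $A_i^{-2}$ has integral zero. By \eqref{symmetric}, the integral of $C_i$ over $z$ is therefore $O(\eps_i(\sigma_{i-1}+\eps_i))$. Freezing $z$ in the vertex, we obtain
\[
 N_1(T_{i,i'})\le C(\rho_i+\lambda\sigma_{i'-1}+\eps_{i'}).
\]

Let $x_j$ be the maximum of $\sigma_i+\rho_i$ over $j-3m\le i<j$, and let $j\ge\ell^3+m$. Write $F_j=F_{j-m}+\sum_{j-m\le i<j}F^{(i)}$. By Lemma~\ref{lem-local}(a), the first term contributes at most $CM^{-m}g^{-2}$ to $\rho_j$.

In the increments, the chains of channel $c$ are bounded by \eqref{chain-bounds}. The term $E_i$ is bounded by \eqref{graph-error}, since $[\,\cdot\,]\le CN_1'$. Chains of the other channels are $O(g^{40})$ on transverse pairs, and the remaining pairs have angular measure $O(\delta)$. Together with \eqref{graph-error} for $Q_j'$ and with \eqref{contraction}, this gives
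\[
 \rho_j\le\ell^C(\lambda x_j+g^{40}),\qquad
 \sigma_j\le\tfrac18\sigma_{j-1}+\ell^C(\lambda x_j+g^{40}).
\]
Initially $x_j\le C\lambda$. Any bound on $x_j$ improves by a factor $g^{1/2}$ after $5m$ further steps, until it reaches $g^{39}$. This takes fewer than $500m$ steps, which proves the first assertion.

Since $N_3'\le g^{-3}N'$, Proposition~\ref{prop-graphs} now gives \eqref{channel-flow} with the stated error.

In a particle--hole channel, \eqref{symmetric} shows that $\pi_1$ has total mass $O(g^{38})$. Freeze $z_1$ in both $f_1$ and $f_2$ in \eqref{chain}. Their oscillation in $z_1$ is at most $g^{38}$ in $L^1(d\vartheta_1)$ and at most $Cg^{-2}$ in $L^\infty$. It is therefore at most $Cg^{18}$ in $L^2$. This proves the last assertion.
\end{proof}

\subsection{The Cooper kernel to second order}

In this subsection and the next, $f_j$ denotes the kernel in the Cooper channel. Let $P$ be the projection on the spin singlet. We normalize $f$ so that the contact vertex of Theorem~\ref{theo-uv}(d) has kernel $-vP$. Put
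\[
 f^0=P\int f\,\frac{d\vartheta'}{2\pi},\qquad f^\perp=f-f^0 .
\]
By rotation invariance, $f^0$ depends only on $z$ and $z'$. By antisymmetry, a constant kernel has $f^\perp=0$.

\begin{lemma}[Initial Cooper kernel]\label{lem-second}
For $j\le3j_1$ we have $|f_j+vP|_{s,s'}\lesssim g^2$. At scale $3j_1$ we have $\langle f_{j_1}^\perp\rangle\lesssim g^3$.
\end{lemma}

\begin{proof}
By \eqref{Wuv}, the vertices of $W^\uv$ vary on the scales $|\omega|\sim\theta^{-1}$ and $|k|\sim\theta^{-1/2}$. On $S_0$, the vertex $W_4^\uv$ therefore differs from its value at zero by $O(g\theta^{1/2})=O(g^3)$, as in Lemma~\ref{lem-local}(a). With \eqref{early}, this proves the first claim.

Let $k_*$ be the radius of the circle $z=\nu_{3j_1}$. Sectors of scale $3j_1$ have diameter $O(\eps_{j_1}^{3/2})$. By Lemma~\ref{lem-local}(a), it suffices to show that $f_{j_1}(p,p')$ is constant up to an error $\lesssim g^3$ when $p,p'$ lie on this circle and are transverse.

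Replace $W_e^\uv$ by $t^{e/2-1}W_e^\uv$. Keep all covariances fixed, and still discard the Taylor polynomial of the two-leg vertex at each step $j\ge0$. The proof of \eqref{early} shows that $F_{j_1}$ is analytic and bounded for $|t|\le\ell^{-C}/g$. The terms of order three and higher are thus $\lesssim g^3$ at $t=1$.

Let $\cC$ be the sum of all covariances between $W^\uv$ and $W_{j_1}$. It vanishes at $\pm p$ and $\pm p'$, so insertions on external legs drop out. The terms of order at most two are then $W_4^\uv$, the vertex $W_6^\uv$ with one tadpole $\cC$, and the three bubbles with two vertices $W_4^\uv$ and two lines $\cC$.

We have $\theta\int|\cC|\lesssim1$ and $\int|\cC|^2\lesssim1$. So the dependence on $p,p'$ through the vertices is $\lesssim g^3$. Only the two particle--hole bubbles depend on $p,p'$ through their lines. They do so through a transfer $(0,q)$ with $c\delta\le|q|\le2k_*$.

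Split the loop integral smoothly at $|\omega|+k^2\sim\theta^{-1/2}$. Above this scale, the lines change the integral with $q$ by at most
\begin{equation}\label{high}
 C\int_{|\omega|+k^2\ge c\theta^{-1/2}}
 \frac{1+|k|}{(|\omega|+k^2)^3}\,d\omega\,dk\le C\theta^{1/4}\le Cg ,
\end{equation}
and the vertices contribute a further factor $O(g^2)$. Below this scale, the vertices equal their values at zero up to $O(g\theta^{1/4})$.

Let $G_*=(i\omega+k^2-k_*^2)^{-1}$. In the lower region, \eqref{symmetric} and \eqref{early} show that $\cC$ equals $G_*$, cut off at $|G_*|^{-1}\sim\eps_{j_1}$, with an error $\lesssim g|G_*|$. This error is supported in $|G_*|^{-1}\ge c\eps_{j_1}$, so it changes the loop integral by $\lesssim g$. Removing the infrared cutoff costs $O((\eps_{j_1}/\delta)^{1/2})$. Indeed, $\int|G_*(\omega,k+q)|\,d\vartheta\le C(\delta|\omega|)^{-1/2}$ near the Fermi circle.

Since \eqref{high} also applies to $G_*$, the loop integral equals, up to a constant and an error $\lesssim g$,
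\[
 \int\frac{d^2k}{(2\pi)^2}\int\frac{d\omega}{2\pi}\,G_*(\omega,k)G_*(\omega,k+q)
 =\int\frac{d^2k}{(2\pi)^2}\,
 \frac{1_{\{|k|<k_*\}}-1_{\{|k+q|<k_*\}}}{k^2-(k+q)^2}.
\]
This is the static polarization of the planar ideal gas. It equals $-1/(4\pi)$ for all $0<|q|\le2k_*$; see~\cite{Stern}.
\end{proof}

\subsection{The Cooper flow}

\begin{proposition}\label{prop-cooper}
If $C_0$ is large enough, the Cooper chains satisfy
\[
 \sum_{j\ge3j_1}\max_{s,s'}|h_j|_{s,s'}\lesssim g ,
\]
where the sum runs over the scales $j\le J$ reached in the induction.
\end{proposition}

\begin{proof}
The measures in \eqref{chain} depend neither on the angle nor on the spin. A chain is therefore the sum of the chain formed with the kernels $f^0$ and the chain formed with the kernels $f^\perp$. By \eqref{chain-bounds} and \eqref{channel-flow},
\[
 \langle f^\perp_{j+1}-f_j^\perp\rangle\lesssim
 \max_{j-m\le i\le j}\langle f_i^\perp\rangle^2+g^{30},\qquad j\ge j_1 .
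\]
By the first part of Lemma~\ref{lem-second}, these increments are $\lesssim g^4$ for $j\le3j_1+m$. The second part then gives $\langle f_j^\perp\rangle\le\ell^{C_1}g^3$ for $3j_1\le j\le3j_1+m$, with an absolute constant $C_1$. As long as twice this bound holds, the later increments are at most $\ell^{C_2}g^6$. For $C_0>C_2$ we conclude that
\begin{equation}\label{perp}
 \langle f_j^\perp\rangle\le2\ell^{C_1}g^3,\qquad 3j_1\le j\le J .
\end{equation}

Define the real number $v_j$ by $f_j^0(\nu_j,\nu_j)=-v_jP$. For $j\le3j_1$ we have $v_j=v(1+o(1))$ and $c_Ug\le v\le Cg$. By Lemma~\ref{lem-cancel}, $f_j^0=-v_jP+O(g^{38})$ on the whole shell when $j\ge j_1-2m$.

The chains with two vertices have lines of scales $(j,j)$ or $(j-1,j)$. They have vertices $f_j$ and $f_{j-1}$, respectively. Hence
\[
 v_{j+1}=v_j-\kappa_jv_j^2-2\kappa_j'v_{j-1}^2
 +O\Bigl(\ell^C\max_{j-m\le i\le j}|v_i|^3+g^{30}\Bigr),
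\]
\[
 \kappa_j=\int C_j(p)C_j(-p)\,dp,\qquad
 \kappa_j'=\int C_{j-1}(p)C_j(-p)\,dp .
\]
Since $A_j(-p)=\overline{A_j(p)}$, formula \eqref{symmetric} gives $c\le\kappa_j\le C$ and $-g\le\kappa_j'\le C$. By induction, $v_i=v_j(1+o(1))$ for $j-m\le i\le j$, and
\[
 cv_j^2\le v_j-v_{j+1}\le Cv_j^2,\qquad
 v_j\ge\frac{c}{v^{-1}+j}\ge g^3 .
\]
In particular $\sum_jv_j^2\le Cg$. This is the step that uses the sign of the interaction.

We also need a bound on $f_j^0$ in norm. Let $j\ge j_1+m$, and write $f_j^0$ as $f_{j-m}^0$ plus $m$ increments. By Lemma~\ref{lem-local}(b) with $n=1$, we have $|f^0_{j-m}(\cdot,p')|_s\le Cv_j$ at scale $j$. In each chain of the increments, bound the first vertex in norm and the others pointwise. This gives a contribution $\lesssim\lambda v_j$. Thus $\langle f_j^0\rangle\le Cv_j$.

By \eqref{chain-bounds} and \eqref{perp}, the sum in the proposition is now $\lesssim\sum_jv_j^2+mg^4+Jg^6\lesssim g$.
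\end{proof}

\subsection{Proof of Theorem~\ref{theo-flow}}

Let $3j_1<j\le J$, and assume \eqref{hyp} at all earlier scales. By \eqref{early} and Lemma~\ref{lem-cancel}, $|a_j-1|+|b_j-1|\lesssim g+Jg^{38}\lesssim g$. So the flow is defined at scale $j$.

Proposition~\ref{prop-graphs} and Lemma~\ref{lem-cancel} give $|F^{(i)}|_\bs\lesssim\lambda^2$ for all $\bs$ and all $j_1\le i<j$. Hence $|F_j|_\bs\lesssim g+J\lambda^2$, which is less than $g^{-2}$.

Now let $\bs$ be admissible and not collinear. By Lemma~\ref{lem-count}(a), its legs are paired in one channel $c$, and the total momentum of each pair is $O(\eps_j/\delta)$. By Lemma~\ref{lem-local}(a), setting this momentum to zero in $F_{j-m}$ costs $O(M^{-m}\delta^{-1}g^{-2})$. Therefore
\[
 |F_j|_\bs\le C|f^c_{j-m}|_{s,s'}+\ell^C\lambda^2
\]
for a transverse pair $s,s'$.

Sum \eqref{channel-flow}, starting from \eqref{early}. Use Lemma~\ref{lem-cancel} in a particle--hole channel and Proposition~\ref{prop-cooper} in the Cooper channel. This gives $|f^c_{j-m}|_{s,s'}\lesssim g$. Hence $|F_j|_\bs\le\ell^Cg\le\lambda$, and the induction is complete. The bound on $N_1(W_j)$ is \eqref{apriori}. \qed

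%%%%%%%%%%%%%%%%%%%%%
\section{The critical-temperature bound}\label{sec-final}
%%%%%%%%%%%%%%%%%%%%%

\subsection{Positive temperature and finite volume}

We keep the units $\mu=1$. In \eqref{representation} we perform the same integrations as in Section~\ref{sec-rg}. We use the same covariances, now periodized, and move the same $\cL_j$ into the measure. At the Matsubara frequencies in the shell, $|\operatorname{Im}A_j|$ and $|\operatorname{Im}(A_j-\chi_j\cL_j)|$ are at least $\pi/(2\beta)$. So each change of measure produces a nonzero constant whose logarithm is $O(L^2)$.

For the same reason, $D_j$ vanishes at all Matsubara frequencies once $\eps_j\le1/\beta$, and we stop there. By \eqref{range} this happens for some $j\le J$. In every step that is performed, the scale $\eps$ satisfies $\beta\eps\ge c$.

In the tree formula we unfold the tree lines to $\XX$, so that only the determinants contain periodized covariances. For large $L$ their Gram constants have the same order as before. We may assume that $\gamma$ was chosen at least four times larger than any of the Gram constants. Lemma~\ref{lem-step} and Lemma~\ref{lem-count} then apply to the resulting map $\cR^{\rm per}$. They also hold for the norms $N^\circ$ and $N^{\circ\prime}$, defined as $N_1$ and $N_1'$ without the weight.

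\begin{lemma}[Finite-size error]\label{lem-size}
In each step, $N^{\circ\prime}(\cR^{\rm per}W-\cR W)\le C(\beta\eps)^{-3}N_1(W)$ for large $L$, provided $N_1(W)\le\frac12$.
\end{lemma}

\begin{proof}
Consider a term of the tree formula. If its $\mathsf d$-diameter exceeds $\beta\eps/2$, the weight supplies the factor $C(\beta\eps)^{-3}$. Otherwise the entries of the two determinants differ by at most $C\gamma^2(\beta\eps)^{-3}$. This follows from \eqref{decay}, or from the corresponding decay of the covariances in Section~\ref{sec-first}. Interpolate linearly between the two $n\times n$ matrices and apply Gram's inequality to the minors. The determinants then differ by at most $Cn^2(\beta\eps)^{-3}\gamma^2(\gamma/2)^{2n-2}\le C(\beta\eps)^{-3}\gamma^{2n}$.
\end{proof}

\subsection{Analyticity and decay of correlations}

\begin{proof}[Proof of Theorem~\ref{theo-main}]
At each scale, write the effective interaction on the torus as $W+X+Y$. Here $W$ is the flow of Sections~\ref{sec-rg} and~\ref{sec-flow}, $W+X$ is the interaction for $\zeta=\eta=0$, and $Y$ is the rest. Initially $X=V^{\rm fs}$ and $Y=V^{\rm ext}$.

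By Theorem~\ref{theo-flow} and Lemmas~\ref{lem-step} and~\ref{lem-size}, one integration turns a small $X$ into a term $X'$ with
\[
 N^{\circ\prime}(X')\le2N^\circ(X)+C\lambda(\beta\eps)^{-3}.
\]
Changing the scale multiplies the norm by at most $CM$, the worst case being two legs. Here $C$ is independent of $M$, and we may assume $CM\le M^2/2$. The first and the last step of Section~\ref{sec-first} cost additional factors $\lesssim1$. In the present units, Theorem~\ref{theo-uv}(b) gives $N^\circ(X)\lesssim(\theta/\beta)^3$ at $\eps=1/\theta$. Summing the geometric series, we obtain at every scale
\[
 N^\circ(X)\lesssim\lambda(\beta\eps)^{-3}+\theta\beta^{-1}(\beta\eps)^{-2}\le C\lambda .
\]

For $Y$, use the unweighted norm in which all sectors of the field legs are summed and each source leg carries a factor $t>0$. Source momenta are not restricted. This norm dominates $N^\circ$. Rooting the trees at a vertex of $Y$ shows that one integration multiplies it by at most $2$, as long as it is small. Refining the sectors of $e$ field legs costs $(CM^{1/2})^e$, while $\alpha\gamma^{e-2}$ changes by $M^{1-3(e-2)/4}$. Each change of scale thus costs a bounded factor.

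The number of steps does not depend on $L$. By Theorem~\ref{theo-uv}(c), the initial norm of $Y$ tends to zero with $t$ and $|\zeta|$. We may therefore choose $t$ and a radius for $\zeta$, both independent of $L$, so that the total norm stays below $\frac12$ in every step.

All cumulant series now converge absolutely, and uniformly in $\zeta$. By analytic continuation in a factor multiplying the interaction, each of them is a logarithm of the corresponding integral. The proof of Lemma~\ref{lem-step} bounds their constant terms by $L^2$ times a number independent of $L$. This proves (i).

After the last step only source legs remain, and the remaining interaction is $\log\cZ(\zeta,\eta)$ up to a constant. Its kernel with $2n$ legs has $L^1$ norm modulo translations at most $C(\beta,\mu)\,t^{-2n}$. Periodizing it and restricting the sources to the times $\beta\ZZ$ proves (ii). Finally, (ii) with $n=2$ and the definition \eqref{Tc} give \eqref{main-bound}.
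\end{proof}

\end{document}
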